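# The central limit theorem for real zeros of random trigonometric, elliptic and Weyl polynomials with general coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the central limit theorem for the number of real zeros of a random trigonometric polynomial whose i.i.d. coefficients have a finite fourth moment. The exponent four cannot be lowered. For elliptic and Weyl polynomials we assume only finite variance, and prove the central limit theorem with the optimal Berry–Esseen rate $n^{-1/4}$. No symmetry or smoothness of the coefficient law is needed.

## 1. Introduction

Let the $\xi_j$ be independent copies of a real random variable $\xi$ with $E\xi=0$ and $E\xi^2=1$. The trigonometric, elliptic and Weyl polynomials are

$$\sum_{j=1}^n(\xi_j\cos jx+\xi_{-j}\sin jx),\qquad \sum_{j=0}^n\binom nj^{1/2}\xi_jx^j,\qquad \sum_{j=0}^n\frac{\xi_jx^j}{\sqrt{j!}}.$$

Let $N_n$ count their zeros with multiplicity, in $[0,2\pi)$ in the first case and in $\mathbb R$ in the others. The zero polynomial is assigned count $0$. Write $N_n^G$ when $\xi$ is Gaussian, and put

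$$d_K(Y)=\sup_x\Big|P\Big(\frac{Y-EY}{\sqrt{\operatorname{Var}Y}}\le x\Big)-\Phi(x)\Big|.$$

### Previous results

For Gaussian coefficients, variance asymptotics and central limit theorems are due to Granville–Wigman [GW] (trigonometric), Bleher–Di [BD] and Dalmao [D] (elliptic), and Do–Vu [DV] (Weyl). From these works we use only that, respectively,

$$\operatorname{Var}N_n^G\sim c_Tn,\quad c_E\sqrt n,\quad c_W\sqrt n,\qquad c_T=0.558\ldots,\quad c_E,c_W>0.\tag{1}$$

Wang, Lu and Liu [WLL] proved $d_K(N_n^G)\le Cn^{-1/4}\log n$ for Weyl polynomials and raised the problem of removing the logarithm. Huang, Su and Wang [HSW] obtained the Wasserstein rate $n^{-1/2}\log^2n$ for Gaussian trigonometric polynomials on a half period.

For general coefficients, central limit theorems were until recently known only for Kac-type polynomials [Ma, NV, DNO]. Aguirre and Nguyen [AN] then proved one, without a rate, for Weyl polynomials with symmetric subgaussian coefficients. Their Conjecture 1.2 asserts the central limit theorem for all the classical ensembles with subgaussian coefficients, and they suggest that $2+\varepsilon$ moments may suffice.

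In the trigonometric case, Bally–Caramellino–Poly [BCP] and Do–Nguyen–Nguyen [DNN] found the asymptotic variance, assuming high moments. Angst and Poly [AP] proved asymptotic normality of certain smooth statistics, but the zero count itself remained open. In the elliptic case even the order of the variance was conjectural [ANW].

### New results

**Theorem 1 (trigonometric polynomials).** Suppose $E\xi^4<\infty$, and let $\omega_n=n^{-1}+E[\xi^4;|\xi|>n^{1/8}]$. Then

$$EN_n=\frac{2n}{\sqrt3}+o(\sqrt n),\qquad \frac{\operatorname{Var}N_n}{n}\to c_T+\frac2{15}(E\xi^4-3)>0,$$

and for large $n$

$$d_K(N_n)\le C\omega_n^{c}\longrightarrow0.$$

Here $c>0$ is absolute and $C$ depends on the law of $\xi$. On the other hand, there is a $\xi$ with $E|\xi|^p<\infty$ for every $p<4$ for which $d_K(N_n)\not\to0$.

**Theorem 2 (elliptic and Weyl polynomials).** Assume only $E\xi=0$ and $E\xi^2=1$. Then $\operatorname{Var}N_n\sim\operatorname{Var}N_n^G$, and for large $n$

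$$cn^{-1/4}\le d_K(N_n)\le Cn^{-1/4},$$

where $c,C>0$ depend on the law of $\xi$.

This proves the conjecture of [AN] for these three ensembles, and shows that $2+\varepsilon$ moments do not suffice for the first. The upper bound in Theorem 2 is new even for Gaussian coefficients. We do not obtain the optimal rate in Theorem 1, and we do not treat pure cosine or general orthogonal ensembles.

### Method

For Theorem 1 we smooth Kac's formula with a kernel whose Fourier transform equals $1$ near the origin. The difference of two such smoothings contains only high frequencies. A bound on characteristic functions therefore makes the errors at distant points almost orthogonal, with no Edgeworth expansion. We then apply Lindeberg's replacement method to the smoothed count, after separating its one-coordinate projections.

For Theorem 2 we use that each part of the real line depends mainly on a short range of coefficients, as in [AN]. The new ingredient is Lemma 7, which excludes near-double zeros by counting leaves of a binary tree. It holds for every coefficient law and loses no power of $\log n$.

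## 2. Tools

Throughout, $n$ is large and $c,C$ are positive constants independent of $n$.

**Jensen's bound.** Let $M(r)$ be the maximum modulus of a nonzero entire function on the disc of radius $r$ about a given point. The function has at most $3\log(M(4r)/M(r))$ zeros in that disc. This is Jensen's formula with radii $2r$ and $3r$, centred where $M(r)$ is attained.

**Esseen's inequality.** For a random vector $Y\in\mathbb R^d$,
$$P(|Y|\le u)\le C_du^d\int_{|\theta|\le1/u}|Ee^{i\theta\cdot Y}|\,d\theta.$$

**Second order Poincaré inequality** [C, Theorem 2.2]. Let $f$ be a $C^2$ function of a standard Gaussian vector, with finite fourth moment. Then
$$d_K(f)\le 2\sqrt5\,(E|\nabla f|^4)^{1/4}(E\|\nabla^2f\|_{op}^4)^{1/4}/\operatorname{Var}f.$$

Next let $f=f(Y)$, where $Y=(Y_1,\dots,Y_m)$ has independent coordinates. Let $Y^A$ be $Y$ with the coordinates in $A$ taken from an independent copy $Y'$. For $j\notin A$, put $\Delta_jf(Y^A)=f(Y^A)-f(Y^{A\cup\{j\}})$.

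**Efron–Stein inequality.** We have $\operatorname{Var}f\le\sum_jE(f-f_j)^2$ whenever $f_j$ does not depend on $Y_j$. The usual martingale proof also gives $|\operatorname{Cov}(f,\tilde f)|\le\sum_j\|\Delta_jf\|_2\|\Delta_j\tilde f\|_2$.

**The Lachièze-Rey–Peccati bound** [LP, Theorem 4.2]. Let $p_A=[\binom m{|A|}(m-|A|)]^{-1}$, so that $\sum_{A\not\ni j}p_A=1$. Put
$$U=\tfrac12\sum_j\sum_{A\not\ni j}p_A\,\Delta_jf(Y)\,\Delta_jf(Y^A),$$
and define $U'$ likewise with the last factor replaced by its absolute value. Then
$$d_K(f)\le\frac{\sqrt{\operatorname{Var}U}+\sqrt{\operatorname{Var}U'}}{\operatorname{Var}f}+\frac{\sum_j\|\Delta_jf\|_6^3}{(\operatorname{Var}f)^{3/2}}.\tag{2}$$

## 3. Smoothing the trigonometric zero count

In this section the coefficients are i.i.d. copies of a variable $\zeta$, which may depend on $n$ and satisfies

$$E\zeta=0,\qquad E\zeta^2=1,\qquad E|\zeta|^p\le C_pn^{(p-4)/2}\quad(p\ge4).\tag{3}$$

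Put
$$F(t)=n^{-1/2}\sum_{j=1}^n\big(\zeta_j\cos(jt/n)+\zeta_{-j}\sin(jt/n)\big),$$
and write
$$X(t)=(F(t),F'(t))=n^{-1/2}\sum_{0<|j|\le n}\zeta_jv_j(t),\qquad |v_j|\le1.$$
Divide the period $[0,2\pi n)$ into $n$ *cells* $I=[t_I,t_I+2\pi)$. Let $N_I$ count the zeros of $F$ in $I$, and let $N=\sum_IN_I$. Fix
$$\varepsilon=n^{-1/1000},\qquad Q=\varepsilon^{-1/32},\qquad\delta=n^{-8}.$$

For fixed $d$, the variance of $\sum_{k=0}^d\theta_kF^{(k)}(t)$ is $n^{-1}\sum_{j=1}^n|\sum_k\theta_k(ij/n)^k|^2\ge c_d|\theta|^2$. Also $|Ee^{iu\zeta}|\le e^{-u^2/4}$ for $|u|\le c$. Hence
$$\Big|E\exp\Big(i\sum_{k=0}^d\theta_kF^{(k)}(t)\Big)\Big|\le e^{-c_d|\theta|^2}\qquad(|\theta|\le c_d\sqrt n).\tag{4}$$

**Lemma 3.** Let $M_I=\max_{|z-t_I|\le28}(|F'(z)|+|F''(z)|)$, and let $\nu_I-1$ be the number of zeros of $F'$ in $I$. Every moment of $M_I$ and $\nu_I$ is bounded uniformly in $n$ and $I$.

*Proof.* Rosenthal's inequality and (3) bound every moment of $F(z)$ for $|\operatorname{Im}z|\le30$. Cauchy's formula then handles $M_I$.

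By (4), Esseen's inequality for $(F',\dots,F^{(d)})(t_I)$ and Cauchy's estimates,
$$P\Big(\max_{|z-t_I|\le7}|F'|\le u\Big)\le C_d(u+n^{-1/2})^d.$$
Jensen's bound gives $P(\nu_I>x)\le C_d(e^{-cx}+n^{-d/2})$. This suffices, because $\nu_I\le2n+1$ and $d$ is arbitrary. ∎

Let $\|\cdot\|_{\mathbb T}$ be the distance to $\mathbb Z$, and put $\alpha_t=t/(2\pi n)$. Call $t$ *good* if $\|q\alpha_t\|_{\mathbb T}\ge Q^4/n$ for all integers $1\le q\le Q$. Call $s,t$ *separated* if $\|\alpha_s-\alpha_t\|_{\mathbb T}\ge Q^7/n$.

A cell is good if all its points are good. All but $O(Q^6)$ cells are good, and only $O(nQ^7)$ pairs of cells contain a non-separated pair of points.

The next lemma adapts a differencing idea used in [DNN, CN].

**Lemma 4.** If $s,t$ are good and separated, and $Q^4\le|\theta|+|\theta'|\le n^9$, then
$$|E\exp(i\theta\cdot X(s)+i\theta'\cdot X(t))|\le e^{-cQ}.$$

*Proof.* Write $\mathsf e(x)=e^{2\pi ix}$. For an independent copy $\zeta'$ we have
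$$|Ee^{iu\zeta}|^2\le1-8E\|u(\zeta-\zeta')/2\pi\|_{\mathbb T}^2.$$
By (3), $|\zeta-\zeta'|/2\pi$ lies in a fixed interval $[c,C]$ with probability at least $c$. Combine the indices $j$ and $-j$ as real and imaginary parts. It then suffices to prove, for every $w\in[c,C]$, that $\sum_{j=1}^n\operatorname{dist}(u_j,\mathbb Z[i])^2\ge Q$, where
$$u_j=\frac w{\sqrt n}\Big[(\theta_1+i\theta_2j/n)\,\mathsf e(j\alpha_s)+(\theta_1'+i\theta_2'j/n)\,\mathsf e(j\alpha_t)\Big].$$

Suppose this fails. Then on some interval $J$ of $L=\lfloor n/Q^2\rfloor$ indices we can write $u=U+r$, with $U_j\in\mathbb Z[i]$ and $\sum_J|r_j|^2\le2/Q$.

Let $D_qu_j=u_{j+q}-u_j$. On sequences $(A+Bj/n)\mathsf e(j\alpha)$, the operator $D_q$ acts on $(A,B)$ by the matrix
$$\begin{pmatrix}\mathsf e(q\alpha)-1&\mathsf e(q\alpha)q/n\\0&\mathsf e(q\alpha)-1\end{pmatrix}.\tag{5}$$
Dirichlet's theorem gives $q\le Q$ with $\|q\alpha_s\|_{\mathbb T},\|q\alpha_t\|_{\mathbb T}\le2Q^{-1/2}$. For this $q$ both matrices have norm $O(Q^{-1/2})$.

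Fix an absolute integer $k$ with $Q^{k/2}\ge n^{10}$. Then $D_q^ku_j$ and $D_q^kr_j$ are $o(1)$ whenever $j,j+kq\in J$, so the Gaussian integers $D_q^kU_j$ vanish. Since $(z^q-1)^k$ divides $(z^{mq}-1)^k$, we also have $D_{mq}^kU_j=0$ whenever $j,j+kmq\in J$. Thus for every $m\le m_0=\lfloor L/(2kq)\rfloor$ there is an interval $J'$ of at least $L/2$ indices with
$$\sum_{J'}|D_{mq}^ku_j|^2=\sum_{J'}|D_{mq}^kr_j|^2\le C/Q.\tag{6}$$

For $\alpha\in\{\alpha_s,\alpha_t\}$ we have $\|q\alpha\|_{\mathbb T}\to0$ and, by goodness, $m_0\|q\alpha\|_{\mathbb T}\ge cQ\to\infty$. So the proportion of $m\le m_0$ with $\|mq\alpha\|_{\mathbb T}<1/10$ is $1/5+o(1)$. Choose $m$ outside both exceptional sets. The matrices (5) for $mq$ then have bounded inverses. Therefore
$$D_{mq}^ku_j=(A+Bj/n)\mathsf e(j\alpha_s)+(A'+B'j/n)\mathsf e(j\alpha_t),$$
with $H=|A|+|B|+|A'|+|B'|\ge cQ^4n^{-1/2}$.

Expand the left side of (6). The two diagonal terms contribute at least $cL^3n^{-2}H^2\ge cnQ^{-6}H^2$. By summation by parts and separation, the cross term is $O(nQ^{-7}H^2)$. The total is at least $cQ^2$, contradicting (6). ∎

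Taking $\theta'=0$, and using (4) and Esseen's inequality, we obtain for every good $s$
$$P(|F(s)|\le u)\le Cu,\qquad P(|X(s)|\le u)\le Cu^2\qquad(u\ge\delta).\tag{7}$$

Fix a real even Schwartz function $\psi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\psi_\eta=\eta^{-1}\psi(\cdot/\eta)$ and
$$a(y)=\max\{0,\min(|y|,2/\varepsilon-|y|)\}.$$
For $\eta\in\{\varepsilon,\delta\}$, with the same function $a$ in both cases, define
$$h_\eta(x,y)=\psi_\eta(x)\,(a*\psi_\eta)(y),\qquad Z_\eta(I)=\int_Ih_\eta(X(t))\,dt.$$

**Proposition 5.** The sum $Z=\sum_IZ_\varepsilon(I)$ satisfies $E(N-Z)^2\le Cn/Q$.

*Proof.* Since $|a*\psi_\eta-a|\le C\eta$,
$$\Big|Z_\eta(I)-\int_I\psi_\eta(F)a(F')\,dt\Big|\le C\int_I|\psi(F/\eta)|\,dt.$$
The right side is bounded. On a good cell its mean is $O(\eta)$, by (7).

Let $N_I(u)$ count the solutions of $F=u$ in $I$. Rolle's theorem gives $N_I(u)\le\nu_I$, and the area formula gives $\int_I\phi(F)|F'|\,dt=\int\phi(u)N_I(u)\,du$. In particular, $N_I+|Z_\eta(I)|\le C\nu_I$ on every cell.

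For a good cell, let $\mathcal E$ be the event that

- $M_I\le\min(\eta^{-1/8},1/\varepsilon)$, and
- $|F|>\sqrt\eta$ at both endpoints of $I$ and at every critical point in $I$.

Take a grid of spacing $\eta^{5/8}$. Given the bound on $M_I$, a critical point with $|F|\le\sqrt\eta$ forces $|X|\le C\sqrt\eta$ at a grid point. So (7) and Lemma 3 give $P(\mathcal E^c)\le C\eta^{3/8}$.

On $\mathcal E$ we have $a(F')=|F'|$ on $I$, and $N_I(u)=N_I$ for $|u|\le\sqrt\eta$. Hence $\int_I\psi_\eta(F)a(F')\,dt=N_I+O(\eta\nu_I)$ there. Hölder's inequality on $\mathcal E^c$ now yields
$$E(Z_\eta(I)-N_I)^2\le C\eta^{1/4}\qquad(I\text{ good}).\tag{8}$$

The cells that are not good contribute $O(Q^6)$ to $\|N-Z\|_2$. By (8), replacing $N_I$ by $Z_\delta(I)$ on all good cells costs $O(1)$ in $L^2$. It remains to bound the second moment of $\sum_{I\text{ good}}R_I$, where $R_I=Z_\delta(I)-Z_\varepsilon(I)$.

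The Fourier transform of $f=h_\delta-h_\varepsilon$ is $O(\varepsilon^{-2})$ and is supported in $1/\varepsilon\le|\theta|\le3/\delta$. For good separated $s,t$, Fourier inversion and Lemma 4 therefore give
$$|Ef(X(s))f(X(t))|\le n^Ce^{-cQ}.$$
For each of the remaining $O(nQ^7)$ pairs of good cells, (8) gives $|ER_IR_{I'}|\le C\varepsilon^{1/4}=CQ^{-8}$. Summing proves the proposition. ∎

## 4. Proof of Theorem 1

Call a quantity *negligible* if it is $O(\omega_n^c)$ for some absolute $c>0$.

### 4.1 Truncation

We use two truncation levels: $K=n^{1/2}$ for the mean and variance, and $K=n^{1/3}$ for the distribution.

Put $p=K^{-4}E[\xi^4;|\xi|>K]$. Let $\mathcal A$ be the union of $\{|\xi|>K\}$ and an independent event of probability $p$. Then
$$p\le P(\mathcal A)\le2p,\qquad E[|\xi|;\mathcal A]\le2Kp,\qquad E[\xi^4;\mathcal A]\le2\omega_n.$$
On $\mathcal A$, replace $\xi$ by $E[\xi\mid\mathcal A]$; if $p=0$, do nothing. Then rescale to variance one, which does not affect zeros. The resulting variable $\zeta$ satisfies (3), $|\zeta|\le CK$ and $\|\zeta-\xi\|_4\le C\omega_n^{1/4}$. Consequently
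$$E[\zeta^4;|\zeta|>2n^{1/8}]\le C\omega_n.\tag{9}$$

The count $N$ with coefficients $\zeta_j$ satisfies $P(N\ne N_n)\le4nK^{-4}\omega_n$, which is negligible at both levels. For $K=n^{1/2}$ we also get $E(N-N_n)^2\le Cn\omega_n$, since both counts are at most $2n$. By Proposition 5 it therefore suffices to study $Z$.

### 4.2 The dependence of $Z$ on one coordinate

Write $h=h_\varepsilon$ and
$$Z(x)=\int_0^{2\pi n}h\Big(n^{-1/2}\sum_jx_jv_j(t)\Big)dt,\qquad x\in\mathbb R^{2n}.$$
The function $h$ is even, and its derivatives of order at most six are bounded by $\Lambda=n^{1/100}$. Orthogonality gives $\int_0^{2\pi n}|n^{-1/2}\sum_jx_jv_j|^2dt\le2\pi|x|^2$. Differentiating under the integral and using Cauchy–Schwarz, we get for $0\le k\le3$
$$\|\nabla^2Z\|_{op}\le C\Lambda,\qquad|\nabla\partial_j^kZ|\le C\Lambda n^{(1-k)/2},\qquad|\partial_i^2\partial_j^kZ|\le C\Lambda n^{-k/2}.\tag{10}$$

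**Lemma 6.** Let $f$ be a function of at most $2n$ independent variables $x_i$ with $Ex_i^2=1$ and $Ex_i^4\le C$. Suppose $|\nabla f|\le1$ and $|\partial_i^2f|\le n^{-1/2}$ everywhere. Then
$$\operatorname{Var}f\le C,\qquad E(f-Ef)^4\le C\big(1+n^{-1}\max_iEx_i^8\big).$$

*Proof.* Assume $Ef=0$. Let $f_i$ and $a_i$ be the values of $f$ and $\partial_if$ when $x_i$ is set to $0$. Then $|f-f_i|\le|a_ix_i|+n^{-1/2}x_i^2$.

The event $|x_i|\le2$ has probability at least $3/4$ and is independent of $(f_i,a_i)$. On it, $|f_i|\le|f|+2$ and $a_i^2\le2(\partial_if)^2+8/n$. Hence
$$\sum_iEa_i^2\le C,\qquad\sum_iEf_i^2(a_i^2+1/n)\le C(1+Ef^2).$$
Efron–Stein gives $Ef^2\le C$. Applied to $f^2$, it gives
$$\operatorname{Var}f^2\le C\sum_iE\big[f_i^2(f-f_i)^2+(f-f_i)^4\big].$$
The second claim follows because $a_i^4\le a_i^2$. ∎

Let $g$ be a standard Gaussian vector in $\mathbb R^{2n}$. Put $\mu=EZ(g)$ and $b_j(x)=E[Z(g)\mid g_j=x]$. The function $b_j$ is even, and
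$$b_j(x)=\int_0^{2\pi n}(h*\gamma_{j,t})\big(xv_j(t)/\sqrt n\big)\,dt,$$
where $\gamma_{j,t}$ is a centred Gaussian density with covariance $\operatorname{diag}(1,1/3)+O(1/n)$.

Now $h$ is the convolution of $\psi_\varepsilon\otimes\psi_\varepsilon$ with the measure $a(y)\,dy$ on the line $x=0$. Putting the derivatives on $\gamma_{j,t}$ shows that $|\nabla^4(h*\gamma_{j,t})(z)|\le C(1+|z|)$. It also shows that $\nabla^2(h*\gamma_{j,t})(0)$ is within $O(\varepsilon)$ of the Hessian at $0$ of $\Phi'(z_1)\,E|z_2+g_1/\sqrt3|$. That Hessian is $(\pi\sqrt3)^{-1}\operatorname{diag}(-1,3)$. Integrating in $t$ gives
$$b_j(x)=b_j(0)+\frac{\beta_j}2x^2+O\Big(\frac{x^4}n\Big(1+\frac{|x|}{\sqrt n}\Big)\Big),\qquad\beta_j=\frac{3(j/n)^2-1}{\sqrt3}+O(\varepsilon).\tag{11}$$

Let $Z_j(x)$ denote $Z$ with its $j$th coordinate equal to $x$. The other coordinates are independent, each either Gaussian or distributed as $\zeta$. We claim that, uniformly in $x$,
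$$\|Z_j^{(k)}(x)-b_j^{(k)}(x)\|_2\le C\Lambda n^{(1-k)/2}\qquad(0\le k\le3).\tag{12}$$
The standard deviation has this bound by (10) and Lemma 6. For the mean, fix $t$ and replace the other coordinates by Gaussians one at a time. Third order Taylor expansion shows that the mean of $\nabla^kh$ changes by $O(\Lambda n^{-1/2})$ in total. Integrating in $t$ and multiplying by $n^{-k/2}$ proves (12).

### 4.3 Replacement by Gaussians

Define
$$W(x)=Z(x)-\mu-\sum_j(b_j(x_j)-\mu),\qquad y_j=b_j(\zeta_j)-Eb_j(\zeta_j).$$
By (11), $|y_j|\le C(1+\zeta_j^2)$ and $Eb_j(\zeta_j)=\mu+O(1/n)$. Let $(g_j,y_j^*)$ be independent centred Gaussian pairs with the covariances of $(\zeta_j,y_j)$. Put
$$S=\frac{W(\zeta)+\sum_jy_j}{\sqrt n}=\frac{Z(\zeta)-\mu+O(1)}{\sqrt n},\qquad S^*=\frac{W(g)+\sum_jy_j^*}{\sqrt n}.$$

We claim that $E\phi(S)-E\phi(S^*)$ is negligible in two cases:

- **(a)** $\phi(u)=u$ or $\phi(u)=u^2$;
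- **(b)** $K=n^{1/3}$, and $\phi',\phi'',\phi'''$ are bounded by $1$.

Replace the pairs one at a time. Let $(x,y)$ be either version of the $j$th pair, and let $S_0$ be the hybrid sum with that pair set to zero. By (12) with $k=0$ and by (11), $\|S_0\|_2\le C\Lambda$. Taylor's formula and (12) express the hybrid sum as $S_0+n^{-1/2}(L+R)$, where
$$L=Ax+y,\qquad R=Bx^2+r(x).$$
Here $S_0,A,B$ and the function $r$ are independent of $(x,y)$, and
$$\|A\|_2\le C\Lambda,\qquad\|B\|_2\le C\Lambda n^{-1/2},\qquad\|r(u)\|_2\le C\Lambda|u|^3/n\quad(u\in\mathbb R).$$
Since $Ex^6\le Cn$, we have $\|L\|_2\le C\Lambda$ and $\|R\|_2\le C\Lambda n^{-1/2}$. As $\phi''$ is bounded,
$$E\phi\Big(S_0+\frac{L+R}{\sqrt n}\Big)=E\phi\Big(S_0+\frac L{\sqrt n}\Big)+\frac{E[R\phi'(S_0)]}{\sqrt n}+O(\Lambda^2n^{-3/2}).$$

In the middle term, the contribution of $Bx^2$ is the same for both pairs. That of $r(x)$ is $O(\Lambda^2n^{-3/2})$, by conditioning on $x$ and using $E|x|^3\le C$.

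The second order Taylor polynomial of the first term also has the same mean for both pairs. Summing over $j$ proves (a).

In case (b) there is a further remainder, at most
$$\frac Cn\Big(\frac{E|A|^3}{\sqrt n}+E\,y^2\min(1,|y|/\sqrt n)\Big).$$
Here $E\zeta^8\le Cn^{4/3}$, so Lemma 6 gives $E|A|^3\le C\Lambda^3n^{1/4}$. The second expectation is negligible by (9). This proves (b).

### 4.4 The limit

We have $ES^*=0$. Since $W$ is even, $W(g)$ is uncorrelated with $\sum y_j^*$. Also $b_j(g_j)-\mu$ is the orthogonal projection of $Z(g)-\mu$ onto the functions of $g_j$. Thus
$$n\operatorname{Var}S^*=\operatorname{Var}Z(g)+\sum_j\big(\operatorname{Var}b_j(\zeta_j)-\operatorname{Var}b_j(g_j)\big).$$
By (9) and $|\zeta|\le C\sqrt n$, the quantity $E\zeta^8/n^2$ is negligible. So by (11) each summand is $\frac14\beta_j^2(E\xi^4-3)$ up to a negligible error. Moreover
$$\frac1{4n}\sum_j\beta_j^2=\frac16\int_0^1(3u^2-1)^2du+O(\varepsilon)=\frac2{15}+O(\varepsilon).$$

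Proposition 5 applies to Gaussian coefficients as well. Hence $\operatorname{Var}S^*$ differs negligibly from
$$s_n^2=n^{-1}\operatorname{Var}N_n^G+\tfrac2{15}(E\xi^4-3).$$
By (1), $s_n^2$ has the limit stated in Theorem 1, which is at least $c_T-4/15>0$. The Kac–Rice formula gives $EN_n^G=2n/\sqrt3+O(1)$, so $n^{-1/2}(\mu-2n/\sqrt3)$ is negligible.

Case (a) with $K=n^{1/2}$ now shows that $n^{-1/2}(EN_n-\mu)$ and $n^{-1}\operatorname{Var}N_n-s_n^2$ are negligible.

By (10), $|b_j''|\le C\Lambda$. Hence $\|\nabla^2W\|_{op}\le C\Lambda$ and $|\nabla W(x)|\le C\Lambda(\sqrt n+|x|)$. The second order Poincaré inequality gives $d_K(S^*)\le C\Lambda^2n^{-1/2}$.

Finally take $K=n^{1/3}$. By Section 4.1 and Proposition 5, case (b) remains true with $(N_n-\mu)/\sqrt n$ in place of $S$. Let $\tau$ be the resulting negligible bound. Smoothing indicators of half-lines at scale $\tau^{1/4}$ shows that the distribution functions of $(N_n-\mu)/\sqrt n$ and $S^*$ differ by $O(\tau^{1/4})+O(d_K(S^*))$. With the estimates of the mean and variance, this shows that $d_K(N_n)$ is negligible.

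### 4.5 The exponent four cannot be lowered

Let $K_0=q_0=1$. For $m\ge1$ put $K_m=100K_{m-1}\sqrt{n_m}$ and $q_m=K_m^{-4}\log K_m$, with integers $n_m$ to be chosen inductively. Let $\xi$ be symmetric, with $P(|\xi|=K_m)$ proportional to $q_m$. All moments of order below four are finite. Rescaling $\xi$ does not affect zeros.

Take $n=n_m$. The constants below depend only on $K_1,\dots,K_{m-1}$. With probability $1-O(n^{-1}\log n)$, all coefficients have modulus at most $K_{m-1}$. Applying the part of the theorem already proved to this bounded conditional law gives $E|N_n-2n/\sqrt3|\le C\sqrt n$.

With probability at least $cn^{-1}\log n$, one coefficient $\xi_j$ with $j\ge0.9n$ has modulus $K_m$, and all others have modulus at most $K_{m-1}$. Condition on this event and on $j$. The large term alternates in sign at the $2j$ points $\pi l/j$, $0\le l<2j$. By Chebyshev's inequality, it dominates the rest at each of these points with probability at least $1-10^{-4}$. So the conditional mean of $N_n$ is at least $1.7n$.

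It follows that $\operatorname{Var}N_n\ge cn\log n$. Choosing $n_m$ large makes $E|N_n-EN_n|/\sqrt{\operatorname{Var}N_n}\le1/m$. The standardized counts then tend to $0$ in probability along $n_m$. This completes the proof of Theorem 1. ∎

## 5. Elliptic and Weyl polynomials: local structure

The notation of Sections 3 and 4 is no longer in force. Write the polynomial as $P_n(x)=\sum_j\xi_jc_jx^j$, and put $\rho_j=\log(c_{j-1}/c_j)$. Let $d_j=j+1$ in the Weyl case and $d_j=\min(j,n-j)+1$ in the elliptic case. In both cases
$$\rho_{j+1}-\rho_j\asymp1/d_j\qquad(1\le j<n).$$

Put $\ell(j)=\sum_{i<j}d_i^{-1/2}$ and $T=\lfloor\ell(n)\rfloor\asymp\sqrt n$. Group the indices into *blocks* $B_l=\{j:\lfloor\ell(j)\rfloor=l\}$, for $0\le l\le T$. Since $|\sqrt{d_{j+1}}-\sqrt{d_j}|\le d_j^{-1/2}$, the values $d_j$ in one block are comparable. Also
$$|\ell(j)-\ell(m)|\le C|j-m|/\sqrt{d_m}.\tag{13}$$
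This is clear if $|j-m|\le d_m/2$. Otherwise it follows from $|\ell(j)-\ell(m)|\le C\sqrt{|j-m|}$.

### 5.1 Local functions

For $s\in[\rho_1-3,\rho_n+3]$, let $m=m(s)$ be an index maximizing $c_je^{js}$. With the convention $1/0=\infty$, put
$$\sigma=\sigma(s)=\Big\lceil\min\Big(\sqrt{d_m},\frac1{(s-\rho_n)_+}\Big)\Big\rceil,\qquad w_j=\sigma^{-1/2}\frac{c_je^{js}}{c_me^{ms}}.$$
Note that $\sigma\le2\sqrt{d_m}$.

Move away from $m$ in either direction, and let $\kappa_i$ be the decrease of $\log w$ at the $i$th step. Since $\log(w_j/w_{j-1})=s-\rho_j$, we have $0\le\kappa_1\le C/\sigma$ and $\kappa_{i+1}-\kappa_i\asymp1/d_{m\pm i}$. It follows that, for an absolute $r_0\in(0,1/2]$,
$$\kappa_i\ge\frac{10r_0}\sigma\quad(i>\sigma),\qquad\kappa_i\le\frac{C(\sigma+i)}{\sigma^2}\quad(i\le n/4,\text{ in the direction of }n/2).\tag{14}$$
For the first bound, either $\sigma=\lceil\sqrt{d_m}\rceil$ and $\kappa_i\ge c\sigma/(d_m+\sigma)$, or else $\kappa_1=s-\rho_n\ge1/\sigma$. The second bound holds because $d_j\ge d_m/2$ in the stated range.

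Put $\lambda_j=r_0(j-m)/\sigma$. The two *local functions* at $s$ are
$$G(z)=\sum_{j=0}^n(\pm1)^j\xi_jw_je^{\lambda_jz}.$$
Each is a nonvanishing multiple of $P_n(\pm e^{s+r_0z/\sigma})$. By (14) and subharmonicity,
$$w_j\le C\sigma^{-1/2}e^{-10|\lambda_j|},\qquad E\max_{|z|\le5}|G|^2\le C,\qquad\min_{x\in[0,1]}\operatorname{Var}G(x)\ge c.\tag{15}$$

### 5.2 Near-double zeros

Define
$$\mathfrak m(G)=\min\Big\{|G(0)|,\ |G(1)|,\ \min_{[0,1]}(|G|+|G'|)\Big\}.$$

**Lemma 7.** Uniformly in $n$ and $s$, the number of zeros of $G$ in $[0,1]$ has bounded moments of every order, and
$$P(\mathfrak m(G)\le e^{-u})\le C\exp(-cu^{1/4})\qquad(0\le u\le n).$$

*Proof.* We perturb $G$ on widely separated scales. A related idea is used in [MY] to rule out double zeros of random power series.

Let $\xi_j',\xi_j''$ be independent copies of the coefficients, and put $\tilde\xi_j=(\xi_j'-\xi_j'')/2$. These variables are symmetric, so the Jensen and Khintchine inequalities give $E|\sum\alpha_j\tilde\xi_j|\ge c|\alpha|$ for every real vector $\alpha$. By Paley–Zygmund there is $a\in(0,1/2)$, depending only on $\xi$, with
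$$P\Big(\Big|\sum\alpha_j\tilde\xi_j\Big|\ge2a|\alpha|\Big)\ge2a.\tag{16}$$
Put $b=\sqrt{5/a}$, and fix an integer $D$ with $e^{-9r_0D}\le a/(100b)$.

Let $1\le r\le c\sqrt n$. For $i\le r$, let $K_i$ consist of the indices whose distance from $m$, in the direction of $n/2$, lies in $[Di\sigma,(Di+1)\sigma)$. For small $c$ these distances are at most $n/4$. On these sets $|\lambda_j|\le Dr$.

Generate the coefficients in $K_i$ by taking all of them from $\xi'$ or all from $\xi''$, according to an independent fair sign $\omega_i$. This preserves their joint law.

*Step 1: one point.* Let $\alpha$ be a real vector, and let $\epsilon_i>0$ be its Euclidean norm on $K_i$. Suppose $\epsilon_{i+1}\le(a/10b)\epsilon_i$ for all $i$. We claim that
$$P\Big(\Big|\sum\alpha_j\xi_j\Big|<a\epsilon_r/2\Big)\le Ce^{-cr}.\tag{17}$$

The sum equals $V_0+\sum_i\omega_iV_i$, where $V_i=\sum_{K_i}\alpha_j\tilde\xi_j$ and the signs are independent of $V_0,\dots,V_r$. Call $i$ *active* if $a\epsilon_i\le|V_i|\le2b\epsilon_i$. These events are independent, and each has probability at least $a$ by (16) and Chebyshev's inequality. So at least $ar/2$ indices are active, except with probability $e^{-cr}$.

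Condition on everything except the active signs. If two patterns of these signs first differ at $i$, the geometric decay of the $\epsilon_i$ shows that
$$\text{the two sums differ in absolute value by between }a\epsilon_i\text{ and }5b\epsilon_i.\tag{18}$$
So at most one pattern lies in the event in (17). This proves the claim.

For $x\in[0,1]$, the weights $\alpha_j=(\pm1)^jw_je^{\lambda_jx}$ of $G(x)$ satisfy, by (14),
$$\epsilon_{i+1}\le\frac a{100b}\epsilon_i,\qquad\epsilon_i\ge e^{-Ci^2}.\tag{19}$$
Hence $P(|G(x)|\le e^{-Cr^2})\le Ce^{-cr}$. By (15) and Jensen's bound, $G$ has more than $Cr^2$ zeros in $[0,1]$ with probability at most $Ce^{-cr}$. The count never exceeds $n$, so its moments are bounded.

Put $L=\lceil20bDr/a\rceil$. On the sets $K_i$, the weights of $G(0)\pm G'(0)/L$ differ from those of $G(0)$ by factors in $[1/2,3/2]$. So the same argument applies to $G\pm G'/L$. Using only the first $c\sqrt r$ sets, it gives
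$$P\big(L^2G^2-G'^2\text{ has more than }ar/4-1\text{ zeros in }[0,1]\big)\le Ce^{-c\sqrt r}.\tag{20}$$
The event in (20) includes the case that the function vanishes identically.

*Step 2: a short interval.* Fix $J=[x,x+1/L]\subset[0,1]$, and let $\epsilon_i$ be as in (19) for the point $x$. Write $G=V_0+\sum_i\omega_iV_i$, where the $V_i$ are now functions. Since $\sup_J|V_i'|\le|V_i'(x)|+\int_J|V_i''|$, we have $\|\sup_J|V_i'|\|_2\le2Dr\epsilon_i$.

Now call $i$ active if
$$2a\epsilon_i\le|V_i(x)|\le b\epsilon_i\qquad\text{and}\qquad\sup_J|V_i'|\le bDr\epsilon_i.$$
This has probability at least $2a-5/b^2=a$. It implies $a\epsilon_i\le|V_i|\le2b\epsilon_i$ throughout $J$. As before, assume that at least $ar/2$ indices are active, and condition on everything except their signs.

Let $\mathcal B$ be the set of patterns $\omega$ for which the event in (20) fails and
$$\min_J(|G_\omega|+|G_\omega'|)<a\epsilon_r/2.$$
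Say that $\omega\in\mathcal B$ *branches at $i$* if some $\omega'\in\mathcal B$ first differs from $\omega$ at $i$. In that case let $y_i\in J$ minimize $|G_{\omega'}|+|G_{\omega'}'|$. By (18) and the derivative bounds,
$$\tfrac a2\epsilon_i\le|G_\omega(y_i)|\le6b\epsilon_i,\qquad|G_\omega'(y_i)|\le5bDr\epsilon_i\le\tfrac L2|G_\omega(y_i)|.$$

By (19), the values $|G_\omega(y_i)|$ for different branching indices differ by a factor greater than $e$. So between any two of the points $y_i$ there is a zero of $L^2G_\omega^2-G_\omega'^2$. Otherwise $|G_\omega'|<L|G_\omega|$ would hold between them, and $\log|G_\omega|$ would vary by at most $L|J|=1$. Thus each $\omega\in\mathcal B$ branches at most $ar/4$ times.

Descend the binary tree of initial segments of $\mathcal B$, tossing a fair coin at each branching. Each element of $\mathcal B$ is reached with probability at least $2^{-ar/4}$, so $|\mathcal B|\le2^{ar/4}$. There are at least $2^{ar/2}$ patterns, so $\mathcal B$ has conditional probability at most $2^{-ar/4}$.

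Cover $[0,1]$ by $L$ such intervals, and use (20) and Step 1 at the endpoints. We obtain $P(\mathfrak m(G)\le e^{-Cr^2})\le Cre^{-c\sqrt r}$. Taking $r=\lfloor c\sqrt u\rfloor$ finishes the proof. ∎

## 6. Proof of Theorem 2

### 6.1 Decomposing the count

Put $s_0=\rho_1-3$ and $s_{i+1}=s_i+r_0/\sigma(s_i)$, continuing as long as $s_i\le\rho_n+3$. The *cell* $\{x\in\mathbb R:s_i\le\log|x|<s_{i+1}\}$ corresponds to $z\in[0,1)$ for the two local functions at $s_i$. Assign it to the index $k$ with $m(s_i)\in B_k$. Let $X_k$ count the zeros of $P_n$ in all cells assigned to $k$.

If $d_j\asymp d$ on $B_k$, then the $s\in[\rho_1,\rho_n]$ with $m(s)\in B_k$ lie in an interval of length $O(d^{-1/2})$. The steps there have length at least $cd^{-1/2}$. Below $\rho_1$ the steps equal $r_0$, and above $\rho_n$ they are at least $c\max(s-\rho_n,n^{-1/2})$. So each $k<T$ receives $O(1)$ cells, and $k=T$ receives $O(\log n)$ cells.

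Put $A_k=1+(\log n)/(1+T-k)$. Then
$$A_k\le(1+|k-l|)A_l,\qquad\sum_kA_k^4\le CT.\tag{21}$$
Regard the blocks as the independent coordinates, so that $\Delta_l$ resamples the coefficients in $B_l$. Write $\vartheta(i)=\exp(-c|i|^{1/4})$, where $c$ may decrease from line to line. We claim that
$$\|\Delta_lX_k\|_6\le CA_k\vartheta(k-l).\tag{22}$$

Let $G$ be a local function of a cell assigned to $k$. For $j\in B_l$, (13) gives $|k-l|\le1+C|\lambda_j|$. By (15) and Cauchy's formula,
$$E\max_{[0,1]}(|\Delta_lG|+|\Delta_lG'|)^2\le C\sum_{j\in B_l}w_j^2e^{4|\lambda_j|}\le Ce^{-c|k-l|}.$$
Suppose the maximum of $|\Delta_lG|+|\Delta_lG'|$ is less than $\mathfrak m(G)$. Then the linear homotopy from $G$ to its resampled version has no multiple zero and no zero at an endpoint, so the count is unchanged. By Markov's inequality and Lemma 7, the count changes with probability at most $C\vartheta(k-l)$. Hölder's inequality and the moment bounds of Lemma 7 give (22).

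### 6.2 Zeros near $0$ and $\infty$

The remaining zeros satisfy $|x|<x_0=e^{\rho_1-3}$ or $|x|>e^{\rho_n+3}$. Let $\nu$ be the largest index maximizing $|\xi_j|c_j(8x_0)^j$, and let $M$ be that maximum. Then
$$\max_{|z|\le4x_0}|P_n|\le2M,\qquad\max_{|z|\le x_0}|P_n|\ge8^{-\nu}M.$$
By Jensen's bound there are at most $7(\nu+1)$ zeros in $|z|\le x_0$.

The numbers $c_j(8x_0)^j$ decrease by a factor of at least two at each step. So $\nu\ge2i$ implies that either $|\xi_j|<1$ for all $j\le i$, or $|\xi_j|\ge2^{j/2}$ for some $j\ge2i$. Thus $\nu$ has exponential tails, uniformly in $n$.

Resampling $B_l$ can change $\nu$ only if its old or new value lies in $B_l$. All indices in $B_l$ are at least $l$, so $\|\Delta_l\nu\|_6\le Ce^{-cl}$.

The same argument for $x^nP_n(1/x)$, with radius $e^{-\rho_n-3}$, gives an index $\nu'$ with exponential tails and $\|\Delta_l\nu'\|_6\le Ce^{-c(T-l)}$. Hence
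$$N^-:=\sum_kX_k\ \le\ N_n\ \le\ N^+:=N^-+7(\nu+\nu'+2),\qquad\|N^+-N^-\|_2\le C.\tag{23}$$
After absorbing $\nu$ and $\nu'$ into the terms $k=0$ and $k=T$, the sum $N^+$ also consists of terms satisfying (22).

### 6.3 The variance

By (22) and the covariance form of Efron–Stein,
$$|\operatorname{Cov}(X_k,X_{k'})|\le CA_kA_{k'}\vartheta(k-k').\tag{24}$$

Fix $R$. We claim that $\operatorname{Cov}(X_k,X_{k'})$ differs by $o(1)$ from its value for Gaussian coefficients, uniformly over $|k-k'|\le R$ and $k,k'\in[\log n,T-\log n]$.

Take any sequence of such pairs. It involves a bounded number of local functions, all with $\sigma\to\infty$. By (15), they are tight as holomorphic functions on $|z|<4$. Pass to a subsequence along which their number is constant and all their covariance and cross-covariance kernels converge. These kernels do not depend on the law of $\xi$.

The coefficient weights tend to zero uniformly and have bounded sum of squares. So Lindeberg's theorem applies, and the local functions have the same joint Gaussian limit for $\xi$ as for Gaussian coefficients.

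By (15), each limiting function has variance bounded below on $[0,1]$. Almost surely it therefore has no zero at an endpoint and, by Bulinskaya's lemma [AW, Proposition 1.20], no multiple zero in $[0,1]$. So the zero counts converge jointly in law. Lemma 7 supplies uniform integrability, which proves the claim.

Sum over $k,k'$, use (21) and (24) for the remaining pairs, and let $R\to\infty$. The variances of $N^-$ for the two coefficient laws differ by $o(T)$. By (23) and (1),
$$\operatorname{Var}N^\pm\sim\operatorname{Var}N_n\sim\operatorname{Var}N_n^G\asymp T.$$

### 6.4 The Berry–Esseen bound

Let $f=N^+$ or $N^-$. By (21) and (22), for $j\ne l$,
$$\|\Delta_jf\|_6\le CA_j,$$
$$\|\Delta_l\Delta_jf\|_6\le C\sum_kA_k\min\{\vartheta(k-j),\vartheta(k-l)\}\le CA_l\vartheta(j-l).$$

Regard $U$ and $U'$ in (2) as functions of the independent pairs $(Y_l,Y_l')$, and resample the $l$th pair. For $j\ne l$, each of $\Delta_jf(Y)$ and $\Delta_jf(Y^A)$ changes by a variable distributed as $\Delta_l\Delta_jf$. Since $\sum_{A\not\ni j}p_A=1$, the change in $U$ or $U'$ has $L^2$ norm at most
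$$CA_l^2+C\sum_{j\ne l}A_jA_l\vartheta(j-l)\le CA_l^2.$$
By Efron–Stein and (21), $\operatorname{Var}U+\operatorname{Var}U'\le CT$. Also $\sum_j\|\Delta_jf\|_6^3\le CT$. So (2) gives $d_K(N^\pm)\le CT^{-1/2}$.

By (23), the distribution function of $N_n$ lies between those of $N^+$ and $N^-$. The three means differ by $O(1)$. So do the three standard deviations, which have order $T^{1/2}$. Hence
$$d_K(N_n)\le CT^{-1/2}\le Cn^{-1/4}.$$

Finally, by Chebyshev's inequality the integer-valued variable $N_n$ has an atom of mass at least $cn^{-1/4}$. Since $\Phi$ is continuous, this gives the lower bound. ∎

## References

- [AN] A. Aguirre, H. H. Nguyen, *Central limit theorem for real zeros of random Weyl polynomials with general coefficients*, arXiv:2609.06754.
- [ANW] A. Aguirre, H. H. Nguyen, J. Wang, *Real roots of random Weyl polynomials with general coefficients: expectation and variance*, arXiv:2511.07735.
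- [AP] J. Angst, G. Poly, *Fluctuations in Salem–Zygmund almost sure central limit theorem*, arXiv:2111.12571.
- [AW] J.-M. Azaïs, M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.
- [BCP] V. Bally, L. Caramellino, G. Poly, *Non universality for the variance of the number of real roots of random trigonometric polynomials*, Probab. Theory Related Fields 174 (2019).
- [BD] P. Bleher, X. Di, *Correlations between zeros of a random polynomial*, J. Stat. Phys. 88 (1997).
- [C] S. Chatterjee, *Fluctuations of eigenvalues and second order Poincaré inequalities*, Probab. Theory Related Fields 143 (2009).
- [CN] N. Cook, H. H. Nguyen, *Universality of the minimum modulus for random trigonometric polynomials*, Discrete Analysis (2021).
- [D] F. Dalmao, *Asymptotic variance and CLT for the number of zeros of Kostlan Shub Smale random polynomials*, C. R. Math. 353 (2015).
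- [DNN] Y. Do, H. H. Nguyen, O. Nguyen, *Random trigonometric polynomials: universality and non-universality of the variance for the number of real roots*, Ann. Inst. H. Poincaré Probab. Statist. 58 (2022).
- [DNO] Y. Do, N. D. V. Nguyen, S. O'Rourke, *Real roots of non-centered random polynomials*, arXiv:2605.26402.
- [DV] Y. Do, V. Vu, *Central limit theorems for the real zeros of Weyl polynomials*, Amer. J. Math. 142 (2020).
- [GW] A. Granville, I. Wigman, *The distribution of the zeros of random trigonometric polynomials*, Amer. J. Math. 133 (2011).
- [HSW] A. Huang, Z. Su, X. Wang, *A quantitative CLT for the zeros of random trigonometric polynomials*, arXiv:2610.16986.
- [LP] R. Lachièze-Rey, G. Peccati, *New Berry–Esseen bounds for functionals of binomial point processes*, Ann. Appl. Probab. 27 (2017); arXiv:1505.04640.
- [Ma] N. B. Maslova, *On the distribution of the number of real roots of random polynomials*, Theory Probab. Appl. 19 (1975).
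- [MY] M. Michelen, O. Yakir, *Limit law for root separation in random polynomials*, preprint, 2025.
- [NV] O. Nguyen, V. Vu, *Random polynomials: central limit theorems for the real roots*, Duke Math. J. 170 (2021).
- [WLL] Y. Wang, D. Lu, S.-H. Liu, *Berry–Esseen bounds for the number of real zeros of Gaussian Weyl polynomials*, arXiv:2609.12734.
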